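\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Th]{Remark}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ord}{\operatorname{Ord}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\cInd}{\operatorname{c-Ind}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\fm}{\mathfrak{m}}
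\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}

\begin{document}
\title[Local-global compatibility without auxiliary places]{Torsion local-global compatibility at $\ell=p$\\ without auxiliary $p$-adic places}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a CM field containing an imaginary quadratic field in which $p$ splits. We prove the potentially semistable form of the Gee--Newton conjecture, up to a nilpotent ideal, for the residually irreducible and decomposed generic torsion Galois representations of Scholze. Nothing is assumed about the number or the degrees of the $p$-adic places. In particular, $F$ may be imaginary quadratic.

The new ingredient is a degree shifting argument that uses corank two boundary strata of large unitary groups.
\end{abstract}
\maketitle
\tableofcontents

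\section{Introduction}
Scholze \cite{Sch15} attached Galois representations to torsion classes in the cohomology of the locally symmetric spaces for $\GL_n$ over a CM field $F$. For automorphy lifting one has to know their restrictions to the decomposition groups above $p$. The expected answer is a conjecture of Gee and Newton \cite[Conjecture 5.1.12]{GN22}, which Hevesi \cite[\S5.3]{Hev23} extended to all weights and inertial types. Hevesi proved it, up to a nilpotent ideal, at those $p$-adic places of the totally real subfield $F^+$ that are accompanied by sufficiently many others. We remove this restriction.

To state the result, let $\cO$ be the ring of integers of a large finite extension $E/\bQ_p$. Let $S_0$ be a finite set of finite places of $F$, stable under complex conjugation and containing the $p$-adic places. Assume, for each place outside $S_0$, that its residue characteristic either splits in an imaginary quadratic subfield of $F$, or is unramified in $F$ and lies below no place of $S_0$. Let $K\subset\GL_n(\mathbf A_F^\infty)$ be a good subgroup, equal to $\GL_n(\cO_{F_v})$ above $p$ and outside $S_0$.

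A dominant weight $\lambda$ and Weil--Deligne inertial types $\tau=(\tau_v)_{v|p}$ determine lattices $\sigma(\lambda_v,\tau_v)^\circ$ in locally algebraic types, and the dual local system $\mathcal V_{(\lambda,\tau)}$ on $X_K$. The spherical Hecke operators outside $S_0$ and the integral Bernstein centres $\fz^\circ_{\lambda_v,\tau_v}$ act on $R\Gamma(X_K,\mathcal V_{(\lambda,\tau)})$. Let $\bT(K)$ be the algebra they generate in the derived category. If $\fm\subset\bT(K)$ is a maximal ideal with $\ov\rho_\fm$ absolutely irreducible, then by \cite{Sch15,NT16} there is a lift
\[
\rho_\fm:G_F\to\GL_n(\bT(K)_\fm/I_0),
\]
where $I_0$ is nilpotent of bounded exponent. For $v|p$ put $\ov\rho_v=\ov\rho_\fm|_{G_{F_v}}$. Let $R^{\lambda_v,\preceq\tau_v}_{\ov\rho_v}$ be the reduced $\cO$-flat quotient of $R^\square_{\ov\rho_v}$ parametrising potentially semistable lifts of weight $\lambda_v$ and type $\preceq\tau_v$. Let $\eta:\fz^\circ_{\lambda_v,\tau_v}\to R^{\lambda_v,\preceq\tau_v}_{\ov\rho_v}[1/p]$ be the map interpolating the local Langlands correspondence. See \cite[\S5]{Hev23} for all these objects.

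\begin{Th}\label{main}
Suppose that $F$ contains an imaginary quadratic field in which $p$ splits, and that $\ov\rho_\fm$ is absolutely irreducible and decomposed generic. There are an integer $N$, depending only on $n$ and $[F:\bQ]$, and an ideal $I\supset I_0$ of $\bT(K)_\fm$ with $I^N=0$, such that the following hold for every place $v|p$.
\begin{enumerate}
\item The map $R^\square_{\ov\rho_v}\to\bT(K)_\fm/I$ classifying $\rho_\fm|_{G_{F_v}}$ factors through $R^{\lambda_v,\preceq\tau_v}_{\ov\rho_v}$.
\item If $z\in\fz^\circ_{\lambda_v,\tau_v}$ and $\eta(z)\in R^{\lambda_v,\preceq\tau_v}_{\ov\rho_v}$, then this map sends $\eta(z)$ to the Hecke operator $z$.
\end{enumerate}
\end{Th}

In particular the $\cO$-flat ring $R^{\lambda_v,\preceq\tau_v}_{\ov\rho_v}$ is non-zero, which gives weight elimination.

\begin{Cor}
Under the same hypotheses, $\ov\rho_\fm|_{G_{F_v}}$ has a potentially semistable lift of weight $\lambda_v$ and type $\preceq\tau_v$ for every $v|p$.
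\end{Cor}

\begin{Rem}
The closest earlier result is \cite[Theorem 1.4]{Hev23}, which builds on the crystalline case of Caraiani--Newton \cite{CN23}. It gives the same conclusion above a place $\bar v$ of $F^+$, provided there is a $p$-adic place $\bar v'\ne\bar v$ with
\begin{equation}\label{deg}
\sum_{\bar v''\neq\bar v,\bar v'}[F^+_{\bar v''}:\bQ_p]\geq\tfrac12[F^+:\bQ].
\end{equation}
This forces $F^+$ to have at least three $p$-adic places. It therefore excludes all $F$ of degree $2$ or $4$, and all $p$ that are inert in $F^+$. No such inequality is needed for Borel-ordinary classes \cite[\S5]{ACC23}.

In characteristic $0$ one can achieve \eqref{deg} by solvable base change, a tool that is not available for general torsion classes. A'Campo, Hevesi, Thorne and Whitmore \cite{AHTW26} have now proved semisimplified compatibility for all regular algebraic cuspidal representations over CM fields. Their argument shifts degrees on $U(n,n)$, and for torsion classes it gives results up to bounded torsion for an auxiliary Hecke operator.
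\end{Rem}

\begin{Rem}
The full conjecture asks for $I=0$, without genericity and without a splitting condition on $p$. We do not prove this. On the other hand, we do prove a version of Theorem~\ref{main} for the $Q$-ordinary part, for every parabolic subgroup $Q$ (Theorem~\ref{tech}).
\end{Rem}

We now outline the proof. By the vanishing theorem of Caraiani--Scholze, the generic middle degree boundary cohomology of $U(h,h)$ is a quotient of a torsion-free Hecke module. The task is to move a given class for $\GL_n$ into that degree while imposing an ordinary condition at $p$. When $F^+$ has one $p$-adic place, this condition leaves no room to move in $U(n,n)$. We introduce an ordinary class $\psi$ for $\GL_k$, with $k\le5$, and an ordinary cusp form $\sigma$ on $U(r,r)$, and we take $h=n+k+r$.

The product of the given class with $\psi$ occurs in two faces $C_A$ and $C_B$ of the boundary cohomology of $\GL_{n+k}$, in degrees that differ by $2n[F^+:\bQ]$. Both receive a map from the cohomology $C$ of $\GL_{n+k}$, about which we know nothing. An ordinary condition on $U(h,h)$ amounts to an ordering of the local constituents of the Galois representations involved. For one family of orderings, the middle degree sees the cone of $C\to C_A$. For another, it sees the cone of $C\to C_B$. So both maps are isomorphisms modulo classes that satisfy local-global compatibility. Modulo such classes $C_A$ is then a non-trivial shift of itself, and must vanish. Both families are available because $\psi$ is a torsion class, whose weight need not be pure.

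Several ingredients are borrowed. Degree shifting, generic twists, and the use of the centre to fill gaps between degrees come from \cite{ACC23}. Parabolic ordinary parts and the extraction of a local lift by an idempotent come from \cite{CN23}. Hida theory with types and $Q$-ordinary compatibility in characteristic $0$ come from \cite{Hev23}.

Sections 2 and 3 collect what we need about boundary cohomology and ordinary parts. Section 4 treats characteristic $0$ and constructs $\psi$ and $\sigma$. Section 5 states the $Q$-ordinary theorem and deduces Theorem~\ref{main}. Section 6 proves the $Q$-ordinary theorem.

\section*{Notation and Conventions}
Our normalisations are those of \cite{Hev23}. Let $F_0\subset F$ be an imaginary quadratic field in which $p$ splits. Let $\Sigma$ be the set of places of $F$ above one of the two $p$-adic places of $F_0$, and put $f=[F^+:\bQ]$. Write $\varpi$ for a uniformiser of $\cO$ and $\bF$ for its residue field. We enlarge $E$ whenever convenient, and we fix $\ov\bQ_p\cong\mathbf C$.

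Galois characters are viewed as characters of general linear groups through the Artin map and the determinant. For $v|p$, fix $\varphi_v\in W_{F_v}$ corresponding to a uniformiser $\varpi_v$. The cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$.

The \emph{weights} of an irreducible locally algebraic representation $V_\mu^\vee\otimes\pi$ of $\GL_j(F_v)$ at an embedding $\iota$ are the integers $\mu_{\iota,i}+j-i$. This representation \emph{matches} a representation $\rho$ of $G_{F_v}$ if $\rho$ is de Rham with these Hodge--Tate weights and $\mathrm{WD}(\rho)^{F\text{-ss}}\cong\mathrm{rec}^T(\pi)$. Its central character is then $(\det\rho)\epsilon^{j(j-1)/2}$. Matching is compatible with twists by de Rham characters.

Let $\ell\neq p$ split completely in $F$. A residual representation is \emph{generic at $\ell$} if, at every place above $\ell$, it is unramified and its Frobenius eigenvalues satisfy $\alpha_i/\alpha_j\ne\ell$ for $i\neq j$. It is \emph{decomposed generic} if such an $\ell$ exists. There are then infinitely many \cite[Lemma 4.3.2]{ACC23}.

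\section{Preliminaries}
\subsection{Completed cohomology}\label{cc}
Put $G_j=\mathrm{Res}_{F/F^+}\GL_j$, and let $U_j$ be the quasi-split unitary group in $2j$ variables. Their locally symmetric spaces have dimensions $j^2f-1$ and $2j^2f$. Their groups of $p$-adic points are $\prod_{v|p}\GL_j(F_v)$ and $\prod_{v\in\Sigma}\GL_{2j}(F_v)$.

Let $H$ be a product of such groups, with group of $p$-adic points $H_p$. Let $S$ consist of the places above a finite set of primes, including $p$ and the primes ramified in $F$. Let $\bT_H$ be the spherical Hecke algebra over $\cO$ outside $S$. From now on a \emph{level} is a neat compact open subgroup $K$ of the finite adelic points away from $p$, hyperspecial outside $S$. For $m\ge1$, let $\pi(H,K)$ be the completed cohomology complex with coefficients in $\cO/\varpi^m$ \cite[\S2.2]{Hev23}. It is a complex of smooth $H_p$-representations with an action of $\bT_H$. Its compactly supported and boundary versions are $\pi_c$ and $\pi_\partial$.

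Let $\chi:G_{F,S}\to(\cO/\varpi^m)^\times$ be trivial on $\det K$. Multiplication by $\chi\circ\det$ identifies $\pi(G_j,K)$ with its twist by $\chi$, where both the action at $p$ and the Hecke action are twisted. This applies to $\epsilon$ at every level.

If $K'\subset K$ is normal, the Hochschild--Serre spectral sequence carries vanishing below a given degree from $K'$ to $K$. Its homological form does the same for vanishing above a given degree. In proving such statements for a product of groups, we may therefore take a product level and $m=1$, and use the K\"unneth formula.

\subsection{Automorphic Galois representations}
\begin{Th}[\cite{Sch15,CS24,Kos21}; see {\cite[\S2.9]{Hev23}}]\label{van}
Let $\fm\subset\bT_H$ be a maximal ideal in the support of the cohomology, where $H=G_j$ or $U_j$.
\begin{enumerate}
\item There is a semisimple representation $\ov\rho_\fm$ of $G_{F,S}$, of dimension $j$ or $2j$ respectively, whose Frobenius characteristic polynomials are the Hecke polynomials modulo $\fm$.
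\item Let $H=U_j$, and let $\ov\rho_\fm$ be generic at a prime not below $S$. At finite level, with coefficients in any finite representation of the level at $p$, we have $H^i_\fm=0$ for $i<j^2f$ and $H^i_{c,\fm}=0$ for $i>j^2f$.
\end{enumerate}
\end{Th}
For $H=G_j$ and $m=1$, the centre acts on $H^*(\pi)_\fm$ with generalised eigencharacter $(\det\ov\rho_\fm)\ov\epsilon^{j(j-1)/2}$. This follows from class field theory and the Chebotarev density theorem.

\subsection{The boundary}\label{bdy}
The Levi subgroup of a standard parabolic subgroup of $H_p$ is a product of general linear groups, its \emph{blocks}. At each place we order them from the top left. For a block $\beta$, let $n_\beta$ be its size. Let $b_\beta$ and $b'_\beta$ be the total sizes of the blocks before and after it at the same place. We normalise parabolic induction by
\[
I_P(\pi)=\Ind_{P_p}^{H_p}\bigl(\pi\otimes\boxtimes_\beta\epsilon^{b'_\beta}\bigr).
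\]

Let $P=MU$ be a standard parabolic subgroup of $H=G_a$ or $U_h$. Let $\pi_P$ be the completed cohomology of the closure of its Borel--Serre stratum, which we call a \emph{face}. The faces for maximal $P$ cover the boundary, and their intersections are the other faces. At infinite level, the fibres of a stratum over the locally symmetric space for $M$ are acyclic modulo $\varpi^m$. Hence, as in \cite[\S3]{NT16} and \cite[\S4.1]{CN23},
\begin{equation}\label{ind}
\pi_P\cong\bigoplus_gI_P\bigl(\pi(M,K_g)\bigr).
\end{equation}
Here $g$ runs over the double cosets $P\backslash H/K$ at the places of $S$ prime to $p$, and $K_g$ is the image of $P\cap gKg^{-1}$ in $M$. Restriction to a smaller face is induced by restriction to the corresponding face for $M$. The algebra $\bT_H$ acts through the Satake transform.

In \eqref{ind} we have twisted the factors of $M$ by powers of $\epsilon$, to the following effect. If $H=G_a$, the Satake transform takes a tuple $(r_i)$ of Galois representations to $\bigoplus r_i$. If $H=U_h$ and $M=G_{a_1}\times\dots\times G_{a_s}\times U_b$, listed from the outside in, it takes $(r_1,\dots,r_s,r_0)$ to
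\begin{equation}\label{sat}
\bigoplus_i(r_i\oplus r_i^\perp)\oplus r_0\epsilon^{b-h},\qquad r^\perp:=r^{c,\vee}\epsilon^{1-2h}.
\end{equation}
At $v\in\Sigma$ the factor $G_{a_i}$ accounts for two blocks of $P$. The \emph{lower} one is $\GL_{a_i}(F_v)$. The \emph{upper} one is obtained from $\GL_{a_i}(F_{v^c})$ by the operation $\Pi\mapsto\Pi^\perp$. This is pullback by the conjugate inverse transpose about the antidiagonal, followed by the twist by $\epsilon^{a_i-2h}$. If $\Pi$ matches $\rho$, then $\Pi^\perp$ matches $\rho^\perp$. The middle block is twisted by $\epsilon^{b-h}$.

In particular, if $\ov\rho_\fm$ is absolutely irreducible, the boundary cohomology of $G_a$ or $U_h$ vanishes at $\fm$.

\section{$Q$-ordinary Hida theory}
\subsection{Ordinary parts and types}\label{hida}
Let $Q=LN_Q$ be a standard parabolic subgroup of $H_p$. A superscript $0$ denotes integral points. Put
\[
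\Ord_Q(\pi)=R\Gamma(N_Q^0,\pi)^{Q\text{-ord}}\otimes\boxtimes_\beta\epsilon^{-b_\beta},
\]
where the first factor is the derived ordinary part of \cite[\S3.1]{Hev23}. With this normalisation $\Ord_Q$ commutes with $\perp$, applied block by block and reversing the order of the blocks. Let $z_\beta$ be the scalar $\varpi_v$ in the block $\beta$. An \emph{eigensystem} is a tuple $\nu=(\nu_\beta)$ in $\ov\bF_p^\times$. A subscript $\nu$ denotes localisation at $z_\beta=\nu_\beta$.

A \emph{type} is a representation $\cT=\boxtimes_v\cT_v$ of $L^0$, where $\cT_v$ is a stable lattice in the tensor product of an irreducible algebraic representation and a finite-dimensional smooth one. It is \emph{increasing} if, at every embedding, the weights of each block are smaller than those of the next block. Let $\fz(\cT_v)$ be the ring of those endomorphisms of $\cInd_{L_v^0}^{L_v}\cT_v$ that come from the Bernstein centre of $L_v$ after inverting $p$. Put $\fz(\cT)=\bigotimes_v\fz(\cT_v)$. This ring contains the $z_\beta^{\pm1}$ and acts on
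\[
\cD_\cT\pi=R\varprojlim_mR\Hom_{L^0}\bigl(\cT/\varpi^m,\Ord_Q(\pi)\bigr).
\]
We write $\cD_\cT\pi/\varpi^m$ for the $m$-th term, and omit $\cT$ when it is clear. We use two facts from \cite[\S\S3.1--3.4]{Hev23}. They hold naturally for $\pi$, $\pi_c$, $\pi_P$ and the cones of the maps between them.
\begin{itemize}
\item[(H1)] $\cD_\cT\pi/\varpi^m$ is the ordinary direct summand of the corresponding cohomology at a finite level $K\mathcal Q(0,c)$, with coefficients in a local system. Here $\mathcal Q(0,c)$ is the group of integral matrices lying in $Q$ modulo $\varpi_v^c$. The local system is dual to the inflation of $(\cT\otimes\boxtimes\epsilon^{b_\beta})/\varpi^m$. Up to powers of the $U_p$-operator, $\fz(\cT)$ acts by Hecke correspondences.
\item[(H2)] Let $\cT$ be increasing. Then $\cD_\cT\pi[1/p]$ is the ordinary direct summand of finite level cohomology with coefficients in $V_\lambda$ tensored with a smooth representation. Here $V_\lambda^\vee$ is the irreducible algebraic representation with the same weights as $\cT$.
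\end{itemize}
By (H1), the groups $H^i(\cD_\cT\pi/\varpi^m)$ are finite, and cohomology commutes with the limit over $m$. Moreover, Theorem~\ref{van}(2) applies to $\cD_\cT\pi$ and $\cD_\cT\pi_c$.

Let $L^1$ be the first congruence subgroup. The \emph{regular type} is $\cO[L^0/L^1]\otimes\boxtimes\epsilon^{-b_\beta}$. It is increasing. Since $L^1$ is pro-$p$, a localisation of $\Ord_Q(\pi)$ is non-zero exactly when the same localisation of $\cD\pi$ is non-zero for the regular type.

\subsection{Ordinary parts of the Bruhat stratification}
Let $P=MU$ be another standard parabolic subgroup. A \emph{cell} $w\in W_M\backslash W/W_L$ distributes the coordinates of each block of $Q$ among the blocks of $P$. This cuts the blocks of $Q$ into \emph{pieces}. The pieces, in the order given by $Q$, are the blocks of a standard parabolic subgroup $Q_w$ of $M_p$. The cell is \emph{unbroken} if every piece is a whole block of $Q$. Let $d_w$ be the number of pairs of coordinates in which the first lies in an earlier block than the second for both $P$ and $Q$. A pair at $v$ is counted with multiplicity $[F_v:\bQ_p]$.

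The following lemma is a form of the computations of Emerton \cite{Eme10} and Hauseux \cite{Hau18}; compare \cite{Hey23}. Part (2) is in \cite[\S3.5]{Hev23}.

\begin{Lemma}\label{geo}
Let $\pi$ be one of the complexes above for $M$. Then $\Ord_QI_P(\pi)$ has a finite functorial filtration with graded pieces $\gr_w$ indexed by the cells.
\begin{enumerate}
\item If $(\gr_w)_\nu\neq0$, then $\Ord_{Q_w}(\pi)_{\nu'}\ne0$ for some eigensystem $\nu'$ whose product over the pieces of each block $\beta$ lies in $\bF_p^\times\nu_\beta$.
\item If $w$ is unbroken, then $\gr_w\cong\Ord_{Q_w}(\pi)[-d_w]$, and $H^{i-d_w}(\cD_\cT\pi)$ is a Hecke-equivariant subquotient of $H^i(\cD_\cT I_P(\pi))$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Write $P^w=w^{-1}P_pw$, and similarly $M^w$ and $U^w$. Put $N'=N_Q\cap P^w$. The Bruhat filtration has graded pieces $\cInd_{Q\cap P^w}^Q\pi^w$, up to the normalising twist. The space $(Q\cap P^w)\backslash Q$ fibres over the profinite set $(L\cap P^w)\backslash L$, on which $Z_LN_Q$ acts trivially. So the graded piece is the space of sections of a sheaf of $Z_LN_Q$-representations on this set. Its stalks are $L^0$-conjugates of $\cInd_{N'}^{N_Q}\pi^w$. Ordinary parts and localisation commute with filtered colimits, so for (1) it suffices to treat this stalk. If $w$ is unbroken, the base is a point and what follows is $L$-equivariant.

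Let $z\in Z_L$ contract $N_Q^0$ strictly. It acts locally nilpotently on the quotient of the stalk by the functions supported on $N'N_Q^0$. By Shapiro's lemma, the ordinary part of the stalk is thus $R\Gamma(N'\cap N_Q^0,\pi^w)[z^{-1}]$. The normal subgroup $N_Q^0\cap U^w$ has dimension $d_w$ and acts trivially on $\pi^w$. The Hecke action of $z$ on its cohomology is nilpotent below degree $d_w$. Its top cohomology is the character $\epsilon(\det\mathrm{Ad})^{-1}$ of $Z_L$, or of $L$ if $w$ is unbroken (see \cite[\S3.5]{Eme10} and \cite[\S3]{Hau18}). The quotient group is $N_Q^0\cap M^w$. Hochschild--Serre therefore gives $\Ord_{Q_w}(\pi)[-d_w]$, twisted by powers of $\epsilon$. The centre of the Levi subgroup of $Q_w$ acts locally finitely on its cohomology, by (H1). This proves (1).

For unbroken $w$, the exponent of $\epsilon$ on a block $\beta$ is a signed sum of sizes of other blocks. Those later for $P$ count positively, from $I_P$. Those later for both $P$ and $Q$ count negatively, and those earlier for both count positively, from the top cohomology. Those earlier for $Q$ count negatively, from $\Ord_Q$. The total is minus the size of the earlier blocks lying in the same block of $P$. This is the normalisation of $\Ord_{Q_w}$.

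Finally, each open union of cells in the filtration is an increasing union of $Q^0$-stable subsets that are open and closed in the next one. The inclusions in the filtration are therefore filtered colimits of $Q^0$-equivariant split injections. They remain injective on $H^*(\cD_\cT(-)/\varpi^m)$, as in \cite[Proposition 2.3.4]{CN23}. All these groups are finite, so we may pass to the limit over $m$.
\end{proof}

\section{Ordinary parts in characteristic $0$}
\subsection{Middle degree cohomology}
We first recall two results. Let $\wt\pi$ be a cohomological representation in the discrete spectrum of $U_b$. Its base change is an isobaric sum of conjugate self-dual discrete representations, compatibly at the primes that split in $F_0$. This is \cite[Theorem A.1]{Shi14}, applied to an extension of $\wt\pi$ to the similitude group as in \cite[Theorem 2.3.3]{ACC23}. So $\wt\pi$ has a Galois representation $r(\wt\pi)$, which at $v\in\Sigma$ matches $V_\lambda^\vee\otimes\wt\pi_v$.

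Suppose that $\wt\pi_v$ occurs in cohomology and that the $Q$-ordinary part of $V_\lambda^\vee\otimes\wt\pi_v$ is non-zero. By \cite[Corollary 4.21, Theorem 4.27 and Remark 4.29]{Hev23}, this ordinary part is irreducible. If it is $\boxtimes\Pi_\beta$ in our normalisation, then $r(\wt\pi)|_{G_{F_v}}$ has an increasing filtration whose graded pieces match the $\Pi_\beta$, in order.

\begin{Prop}\label{mid}
Let $H=U_b$ and $d=b^2f$. Let $\cT$ be increasing, and localise at an eigensystem $\nu$ and at a maximal ideal generic at a prime not below $S$. Then $H^d(\cD\pi)$ is torsion-free and surjects onto $H^d(\cD\pi_\partial)$.

Suppose that $H^d(\cD\pi_\partial)$ is torsion. Then the image $\wt T$ of $\bT_H\otimes\fz(\cT)$ in $\mathrm{End}\,H^d(\cD\pi)$ is finite, flat and reduced. Each $x:\wt T\to\ov\bQ_p$ has an associated representation $r_x$ of $G_{F,S}$. For $v\in\Sigma$, the restriction $r_x|_{G_{F_v}}$ has an increasing filtration whose graded pieces match irreducible representations $\Pi_{x,\beta}$. The space $\Hom_{L_v^0}(\cT_v,\boxtimes\Pi_{x,\beta})$ is non-zero, and $\fz(\cT_v)$ acts on it through $x$.
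\end{Prop}
\begin{proof}
The first assertion follows from the vanishing of $H^{d-1}(\cD\pi/\varpi)$ and $H^{d+1}(\cD\pi_c)$. Let $\mathcal H$ be the colimit, over the levels at $p$, of the localised groups $H^d(X,V_\lambda)$. The proof of \cite[Proposition 6.5]{Hev23} identifies $H^d(\cD\pi)[1/p]$, Hecke-equivariantly, with the $\nu$-part of the space of $L^0$-maps from $\cT$ to the ordinary part of $V_\lambda^\vee\otimes\mathcal H$. That step uses only Theorem~\ref{van}(2).

By the torsion hypothesis and (H2), we may replace $\mathcal H$ by its interior part. Interior classes are represented by square-integrable harmonic forms. So the interior part is a direct sum of finite parts of discrete automorphic representations, and the two results above apply.
\end{proof}

\begin{Cor}\label{weakU}
Let $\fm\subset\bT_{U_b}$ be generic at a prime not below $S$. Suppose that $\Ord_Q(\pi)_{\fm,\nu}\neq0$ and $\Ord_Q(\pi_\partial)_{\fm,\nu}=0$. For each block $\beta$ at $v$, the value $\nu_\beta$ is an element of $\bF_p^\times$ times a product of $n_\beta$ eigenvalues of $\ov\rho_\fm(\varphi_v)$.
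\end{Cor}
\begin{proof}
For the regular type, $\cD\pi=\cD\pi_c$ is non-zero and concentrated in degree $d$. Take a point $x$ in Proposition~\ref{mid}, and compare central characters with determinants.
\end{proof}

\subsection{Lifting local representations}
The next lemma adapts \cite[\S3.2]{CN23}.

\begin{Lemma}\label{lift}
Let $\wt T$ be a finite flat local $\cO$-algebra with $\wt T[1/p]=\prod_xE$. Let $r=(r_x)$ be a continuous representation of $G_F$ over $\wt T[1/p]$ with characteristic polynomials in $\wt T$. Let $\wt T\to\Lambda$ be a local map to an Artinian ring with residue field $\bF$, taking these polynomials to those of a representation $\rho\oplus\rho'$ over $\Lambda$. Assume that:
\begin{enumerate}
\item $\ov\rho$ is absolutely irreducible of dimension $n$;
\item $\ov\rho(\varphi_v)$ and $\ov\rho'(\varphi_v)$ have no common eigenvalue;
\item each $r_x|_{G_{F_v}}$ has a subquotient $\rho_x$ on which the characteristic polynomial of $\varphi_v$ reduces to that of $\ov\rho(\varphi_v)$.
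\end{enumerate}
Then there is $\wt\rho:G_{F_v}\to\GL_n(\wt T)$ whose specialisations are the $\rho_x$ and whose image over $\Lambda$ is conjugate to $\rho|_{G_{F_v}}$.
\end{Lemma}
\begin{proof}
Let $\mathcal B$ be the finite $\wt T$-algebra generated by $r(G_F)$. By Hensel's lemma there is a polynomial in $\varphi_v$ over $\wt T$ that acts as $1$ on $\rho$, as $0$ on $\rho'$, and as an idempotent $e\in\mathcal B$ of rank $n$ on each $r_x$. The only simple $\mathcal B$-module not killed by $e$ is $\ov\rho$. Lifting matrix units gives $e\mathcal Be=M_n(e_{11}\mathcal Be_{11})$. Since $e_{11}$ has rank one, each element of $e_{11}\mathcal Be_{11}$ is $e_{11}$ times its trace. So $e\mathcal Be=M_n(\wt T)$.

Write $\rho_x=V_2/V_1$. Then $e$ is $1$ on $V_2/V_1$ and kills $V_1$ and $r_x/V_2$. Hence $\wt\rho(g)=er(g)e$ is multiplicative on $G_{F_v}$ and specialises to $\rho_x$.

Let $y\in\wt T[G_F]$ vanish in $\mathcal B$. Then $yy'$ has trace zero on $\rho\oplus\rho'$ for every $y'\in\Lambda[G_F]$. By (1) and (2), we may take $\rho'(y')=0$ with $\rho(y')$ arbitrary, so $\rho(y)=0$. Thus $\rho$ factors through $\mathcal B$ and sends $e$ to $1$. The resulting map $M_n(\wt T)\to M_n(\Lambda)$ is conjugate to the standard one.
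\end{proof}

\subsection{Auxiliary ordinary forms}
\begin{Lemma}\label{aux}
Let $\ell\neq p$ be an odd prime that splits completely in $F$. Let $H=G_k$ or $U_r$, and let $Q$ be the Borel subgroup. For some level, with $\ell$ not below $S$, and some increasing type of rank one, $H^*(\cD\pi(H))[1/p]$ contains an eigenvector for $\bT_H$ and the $z_\beta$ whose Galois representation is residually absolutely irreducible and generic at $\ell$.

For $G_k$, the sum of the weights at $\iota$ and $\iota c$ can be taken independent of $\iota$. For $U_r$, the weights can be any given integers $s_1<\dots<s_{2r}$, the same at all embeddings inducing places of $\Sigma$.
\end{Lemma}
\begin{proof}
Put $j=k$ or $2r$. Choose a cyclic totally real field of degree $j$, linearly disjoint from $F$, in which $p$ and $\ell$ split completely. Let $F'$ be its compositum with $F$. The places of $F'$ above $v|p$ are indexed by the $j$ places above $p$ of the cyclic field. Choose an algebraic Hecke character $\chi$ of $F'$, unramified above $\ell$, of parallel weight $s_i$ at the $i$-th place above each $v\in\Sigma$. Here $s_1<\dots<s_j$. For $U_r$ we require the unitary normalisation of $\chi$ to restrict to the quadratic character of $F'/F'^+$, and $\chi\chi^c=\epsilon^{1-2r}$. This is compatible with the infinity type.

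Twist by $\chi'/\chi'^c$, where $\chi'$ is a finite order character given by the Grunwald--Wang theorem. We can arrange that, above each $\ell$-adic place of $F$, no two values of $\ov\chi$ on Frobenius elements have ratio $1$ or $\ell$. Then $\Ind\ov\chi$ is absolutely irreducible and generic at $\ell$. By automorphic induction \cite[Ch.~3, \S6]{AC89}, $\Ind\chi$ comes from a regular algebraic cuspidal representation $\Pi$ of $\GL_j(\mathbf A_F)$. For $v|p$, the component $\Pi_v$ is an irreducible principal series. Its Jacquet module contains the local components of $\chi$ in every order. In the order of increasing weights the eigenvalues are units, so $\Pi_v$ is ordinary. This settles the case of $G_k$.

For $U_r$, the representation induced from the unitary normalisation of $\chi$ is conjugate symplectic. So the Asai $L$-function of $\Pi$ governing stable base change has a pole at $1$. By \cite[Theorem 3.1]{GRS11}, $\Pi$ is then the weak base change of a globally generic cuspidal representation of $U_r$. This base change respects archimedean parameters \cite{CPSS11}, so the archimedean components are discrete series of the required weight. The components at $v\in\Sigma$ are the $\Pi_v$, by \cite{Shi14}. In both cases cuspidal cohomology injects into cohomology, and (H2) applies.
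\end{proof}

\section{A $Q$-ordinary torsion compatibility theorem}
Fix a standard parabolic subgroup $Q$ of $(G_n)_p$, an increasing type $\cT$, a place $v|p$ and a residual representation $\ov\rho_v$ of $G_{F_v}$. Consider pairs $(\rho_x,\Pi_x)$ of the following kind:
\begin{itemize}
\item $\Pi_x=\boxtimes\Pi_{x,\beta}$ is an irreducible locally algebraic $\ov\bQ_p$-representation of $L_v$, with the weights of $\cT_v$, such that $\Hom_{L_v^0}(\cT_v,\Pi_x)\ne0$;
\item $\rho_x:G_{F_v}\to\GL_n(\ov\bZ_p)$ lifts $\ov\rho_v$, and $\rho_x[1/p]$ has an increasing filtration whose graded pieces match the $\Pi_{x,\beta}$, in order.
\end{itemize}
Each pair defines a homomorphism $R^\square_{\ov\rho_v}\otimes_\cO\fz(\cT_v)\to\ov\bQ_p$. Let $\fa_v$ be the intersection of their kernels.

\begin{Th}\label{tech}
There is an integer $N_0$, depending only on $n$ and $f$, with the following property. Let $\Lambda$ be an Artinian local $\cO/\varpi^m$-algebra with residue field $\bF$, and let $\theta:\bT_{G_n}\otimes\fz(\cT)\to\Lambda$ be an $\cO$-algebra homomorphism. Let $\rho:G_{F,S}\to\GL_n(\Lambda)$ be a continuous representation whose Frobenius characteristic polynomials are the images of the Hecke polynomials. Suppose that $\ov\rho$ is absolutely irreducible and decomposed generic. For a level $K$, let $\mathfrak J$ be the annihilator of $H^*(\cD_\cT\pi(G_n,K)/\varpi^m)$. Then, for every $v|p$,
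\[
(\fa_v\Lambda)^{N_0}\subset\theta(\mathfrak J)\Lambda,
\]
where $\fa_v$ maps to $\Lambda$ through $\rho|_{G_{F_v}}$ and $\theta$.
\end{Th}

\begin{Cor}\label{weakG}
Let $\fm\subset\bT_{G_n}$ have $\ov\rho_\fm$ absolutely irreducible and decomposed generic. Suppose that $\Ord_Q(\pi(G_n,K))_{\fm,\nu}\neq0$. For each block $\beta$ at $v$, the value $\nu_\beta$ is an element of $\bF_p^\times$ times a product of $n_\beta$ eigenvalues of $\ov\rho_\fm(\varphi_v)$.
\end{Cor}
\begin{proof}
Apply Theorem~\ref{tech} for this $Q$, with the regular type, $\Lambda=\bF$, and $\theta$ a character above $(\fm,\nu)$ in the support of the cohomology. We get $\fa_v\Lambda=0$. If $\rho^\square$ is the universal lift, then $\fa_v$ contains the characteristic polynomial of $(\epsilon^{n_\beta(n_\beta-1)/2}\wedge^{n_\beta}\rho^\square)(\varphi_v)$ evaluated at $z_\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, assuming Theorem~\ref{tech}]
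Take $S\supset S_0$, $Q=(G_n)_p$ and $\cT_v=\sigma(\lambda_v,\tau_v)^\circ$. Then $\cD_\cT\pi=R\Gamma(X_K,\mathcal V_{(\lambda,\tau)})$ and $\fz(\cT_v)=\fz^\circ_{\lambda_v,\tau_v}$. By \cite[Theorem 2.12]{Hev23}, each $\rho_x$ above has type $\preceq\tau_v$. So $\fa_v$ contains the kernel of $R^\square_{\ov\rho_v}\to R^{\lambda_v,\preceq\tau_v}_{\ov\rho_v}$. It also contains $y-z$ whenever $y\in R^\square_{\ov\rho_v}$ lifts $\eta(z)$.

Let $I\supset I_0$ be the ideal generated by the images of all the $\fa_v$. Apply Theorem~\ref{tech} to the quotient of $\bT(K)_\fm$ by $I_0$ and the annihilator of $H^*(X_K,\mathcal V_{(\lambda,\tau)}/\varpi^m)_\fm$. A power of $I$, bounded in terms of $n$ and $f$, kills this cohomology for every $m$. It therefore kills the integral cohomology. In the derived category, a composite of $n^2f$ endomorphisms that vanish on cohomology is zero, since the complex has at most $n^2f$ non-zero cohomology groups. This bounds the exponent of $I$.
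\end{proof}

\section{Proof of Theorem~\ref{tech}}
We use descending induction on the total number of blocks of $Q$ over all $v|p$. Thus \emph{Corollary~\ref{weakG} may be used for every parabolic subgroup with more blocks than $Q$, at every level}. Nothing else is taken from the induction, so the exponent does not accumulate. Choose $\Sigma$ to contain the given place $v$, and conjugate $K$ into the integral points.

\subsection{The auxiliary data}\label{data}
Fix an odd prime $\ell$, not below $S$, at which $\ov\rho$ is generic. We shall enlarge $S$, always avoiding $\ell$. This is harmless, since it replaces $\mathfrak J$ by a subset. Choose $k\in\{2,3,5\}$ different from $p$ and $n$, and put $a=n+k$. Lemma~\ref{aux} for $G_k$ gives a Galois representation $\psi_0$, a type $\cT_0$ and a level $K_0$.

\subsubsection*{Orderings}
We use words in the letters $\rho^\pm,\psi^\pm,\sigma$. Put
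\[
Y=\rho^+(\psi^+)^k,\qquad X=\psi^-\rho^-(\psi^-)^{k-1},\qquad\alpha=3a^2.
\]
For $0\le i\le a^2$, define two shuffles of $X$, $Y$ and a power of $\sigma$:
\begin{align*}
\omega_A(i)&=\psi^-\rho^-(\psi^-)^{k-2}\,\sigma^\alpha\,Y\,\sigma^\gamma\,\psi^-,&\gamma&=(a-1)\alpha+i-a,\\
\omega_B(i)&=\psi^-\,\sigma^\gamma\,Y\,\sigma^\alpha\,\rho^-(\psi^-)^{k-1},&\gamma&=(a-1)(\alpha+a)-i.
\end{align*}
Append one more $\sigma$ if necessary, so that the number of letters $\sigma$ is even, say $2r$. Put $h=a+r$ and $d=h^2f$.

A word defines a parabolic subgroup $\wt Q$ of $(U_h)_p$. At each $v\in\Sigma$, the letter $\rho^+$ stands for the blocks of $Q_v$, and $\rho^-$ for those of $Q_{v^c}$ in reverse order. Every other letter stands for a block of size one. Likewise $Y$ at $v$, and the reverse of $X$ at $v^c$, define a parabolic subgroup $Q_a$ of $(G_a)_p$. It is the same for all the words.

The \emph{height} of a coordinate is the number of letters $\sigma$ before it. Let $e_\rho$ be the total height of the $n$ coordinates in $\rho^+$, minus that of the coordinates in $\rho^-$. Define $e_\psi$ similarly. Let $\inv$ count the pairs in which a coordinate of $Y$ precedes one of $X$. We find:
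\begin{equation}\label{table}
\begin{array}{c|ccc}
&e_\rho&e_\psi&\inv\\\hline
\omega_A(i)&n\alpha&a-i-n\alpha&a\\
\omega_B(i)&-n\alpha&a(a-1)-i+n\alpha&a(a-1)
\end{array}
\end{equation}
In both cases $\inv-e_\rho-e_\psi=i$, and $e_\rho$, $e_\psi$ have opposite signs and absolute value at least $2a^2$.

\subsubsection*{Weights}
Choose $m'$ so that $p^{m'}$-th powers of principal units at $p$ are $1$ modulo $\varpi^m$ under every embedding. Let $\delta_\iota$ be the sum of the weights of $\cT$ at $\iota$. Since $p\nmid k$, there are integers $\mu_\iota$ with $k\mu_\iota+\delta_\iota\equiv0\pmod{p^{m'}}$.

By Chevalley's theorem \cite{Che51}, every finite index subgroup of $\cO_F^\times$ contains a congruence subgroup of level prime to $p\ell$. The group $(\ov\bZ_p/\varpi^m)^\times$ is divisible. So there is a character $\xi:G_F\to(\cO/\varpi^m)^\times$, unramified above $\ell$, which on the units at $p$ is the reduction of the algebraic character of weights $(\mu_\iota)$. Translate the weights of $\cT_0$ by $(\mu_\iota)$. Any integers congruent to these modulo $p^{m'}$ are the weights of a rank one type $\kappa$ with $\kappa\equiv\cT_0\xi\pmod{\varpi^m}$, as one sees by correcting with Teichm\"uller characters.

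Choose real numbers $x_1<0<x_2<\dots<x_k$ and $0<y_1<\dots<y_k$, with $y_k$ smaller than every gap in the first sequence. For each word, choose real numbers $t,s_1,\dots,s_{2r}$ so that the word is spelled out by placing
\[
\rho^\pm\text{ at }\pm t,\qquad\psi^+\text{ at }y_j+t,\qquad\psi^-\text{ at }x_j-t,\qquad\sigma\text{ at }s_j.
\]
These conditions are open. So we may take the $x_j,y_j,t,s_j$ for each word to be linearly independent over $\bQ$. Multiply all of them by one large number and round to integers. Below, $O(1)$ is independent of this number.

Take $\kappa$ with weights $y_j+O(1)$ at each $\iota$ inducing a place of $\Sigma$, and $-x_j+O(1)$ at $\iota c$. Put $\cT_a=\cT\boxtimes\kappa$, a type for $Q_a$. We can arrange:
\begin{itemize}
\item[(W1)] The sum of all the weights of $\cT_a$ at $\iota$ and $\iota c$ is independent of $\iota$.
\end{itemize}
Indeed, this already holds modulo $p^{m'}$, by the choice of $\mu_\iota$.

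For each word, apply Lemma~\ref{aux} to $U_r$ with the weights $s_j$, and call the Galois representation $\sigma$. Define a type $\wt\cT$ for $\wt Q$ as follows. On $Y$ it is $\cT_a\epsilon^{-t}$ at $v$. On $X$ it is $(\cT_a\epsilon^{-t})^\perp$, taken from $v^c$. On the remaining blocks it is the type of $\sigma$ twisted by $\epsilon^{-a}$. If the scale is large, then $\wt\cT$ is increasing, and linear independence gives:
\begin{itemize}
\item[(W2)] If four distinct weights of $\wt\cT$ at one embedding satisfy $w_1-w_2=w_3-w_4$, then all four belong to the letters $\rho^\pm$.
\end{itemize}

\subsubsection*{Twists}
Enlarge $\bF$ to contain all residual eigenvalues of the data chosen so far. Take roots of unity $\zeta_1,\dots,\zeta_4$ whose orders are distinct primes larger than $a$ and not dividing $p|\bF^\times|$. The \emph{colour} of an element of $\ov\bF_p^\times$ is its projection to the product of the primary components for these four primes. Now enlarge $\cO$ again.

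By Grunwald--Wang there are characters $\chi_1,\chi_2$ of finite order, unramified above $p\ell$, with
\[
\chi_1(\Frob_u)=\zeta_1,\quad\chi_1(\Frob_{u^c})=\zeta_2^{-1},\quad\chi_2(\Frob_u)=\zeta_3,\quad\chi_2(\Frob_{u^c})=\zeta_4^{-1}
\]
for all $u$ in $\Sigma$ or above a chosen $\ell$-adic place of $F_0$. For each word, put
\[
\rho^+=\rho\chi_1\epsilon^{-t},\qquad\psi^+=\psi_0\xi\chi_2\epsilon^{-t},\qquad\rho^-=(\rho^+)^\perp,\qquad\psi^-=(\psi^+)^\perp,
\]
\[
\varrho=\rho^+\oplus\rho^-\oplus\psi^+\oplus\psi^-\oplus\sigma\epsilon^{-a}.
\]
This is a representation over $\Lambda$. At each such $u$, the residual Frobenius eigenvalues of the five summands have colours $\zeta_1,\zeta_2,\zeta_3,\zeta_4,1$ respectively. So the summands are residually irreducible and distinct, and $\ov\varrho$ is generic at $\ell$.

Put $\bT=\bT_{G_a}\otimes\fz(\cT_a)$. Apply the Satake transform, untwist by $\chi_1$ and $\xi\chi_2$, and take the eigenvalues of $\psi_0$. This gives the first map in
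\begin{equation}\label{theta}
\theta_a:\bT\to(\bT_{G_n}\otimes\fz(\cT))/\varpi^m\xrightarrow{\theta}\Lambda.
\end{equation}
For a word $\omega$, let $\wt\bT$ be obtained from $\bT_{U_h}\otimes\fz(\cT_a)$ by adjoining $z_\beta^{\pm1}$ for the letters $\sigma$. The Satake transform, the twist by $\epsilon^{-t}$ and the eigenvalues of $\sigma$ give $\mathcal S_\omega:\wt\bT\to\bT$. The map $\theta_a\mathcal S_\omega$ takes the Hecke polynomials to those of $\varrho$.

\emph{From now on all complexes for $G_a$ and $U_h$ are localised at the spherical maximal ideal and the eigensystem $\nu$ given by $\theta_a$ and $\theta_a\mathcal S_\omega$ respectively.} For a block $\beta$ of $\wt Q$, the colour of $\nu_\beta$ is the $n_\beta$-th power of the colour of its letter.

\subsubsection*{Levels}
Let $K'$ be a principal congruence level for $G_a$, and put $\cE=\cO_F^\times\cap K'$. Take $K'$ so small that:
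\begin{itemize}
\item $\cE$ consists of totally positive units of $F^+$, and acts trivially on the smooth part of $\cT_a$;
\item $K'\cap(G_n\times G_k)\subset K\times K_0$, and $\chi_1$ and $\xi\chi_2$ are trivial on the determinants of its two components.
\end{itemize}
By Chevalley's theorem there is a compact open subgroup $V$ of the prime-to-$p$ finite ideles, maximal above $\ell$, with $V\cap\cO_F^\times\subset\cE^a$. Put $K_a=K'\cap\det^{-1}(V\cE^a)$. This is normal in the group of integral points, and
\begin{equation}\label{units}
\cO_F^\times\cap K_a=\cE,\qquad\cO_F^\times\cap\det K_a=\cE^a.
\end{equation}
For $U_h$, take the product of $K_a\times K_\sigma$ with a deep principal congruence subgroup, where $K_\sigma$ is a small level for $\sigma$. For the Levi subgroup $G_a\times U_r$, the summand $g=1$ of \eqref{ind} then has level $K_a\times K_\sigma$.

\subsection{The boundary cohomology}
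Let $P_A$ and $P_B$ be the standard parabolic subgroups of $G_a$ with block sizes $(k,n)$ and $(n,k)$. They give the only faces that survive localisation. Put
\[
C=\cD_{\cT_a}\pi(G_a,K_a),\qquad C_A=\cD_{\cT_a}\pi_{P_A},\qquad C_B=\cD_{\cT_a}\pi_{P_B}.
\]
Let $Z_A$ and $Z_B$ be the fibres of $C\to C_A$ and $C\to C_B$.

Now fix a word. By \eqref{sat}, only five faces of $U_h$ survive. We name the complexes $\cD_{\wt\cT}\pi_P$ after their Levi subgroups:
\[
\begin{array}{lll}
W_n:\ G_n\times U_{k+r},&W_k:\ G_k\times U_{n+r},&W_a:\ G_a\times U_r,\\
A:\ G_n\times G_k\times U_r,&B:\ G_k\times G_n\times U_r.
\end{array}
\]
They decompose according to whether the general linear factors carry $\rho^s$ and $\psi^{s'}$, for signs $s,s'$. The non-zero restriction maps are
\begin{equation}\label{maps}
W_n^s\to A^{s+}\oplus A^{s-},\qquad W_k^{s'}\to B^{+s'}\oplus B^{-s'},\qquad W_a^{ss'}\to A^{ss'}\oplus B^{ss'}.
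\end{equation}
Let $W_{n,c}^s$ and $W_{k,c}^{s'}$ be the fibres of the first two. They are induced from the compactly supported cohomology of the Levi subgroups. Let $u^j$ be the sum of the maps \eqref{maps} on $H^j$. Mayer--Vietoris gives
\begin{equation}\label{mv}
0\to\operatorname{coker}u^{d-1}\to H^d(\cD\pi_\partial)\to\ker u^d\to0.
\end{equation}

For each of these summands there is an unbroken \emph{expected cell}. In it, the lower block of a factor carrying $\rho^s$ consists of the letter $\rho^s$, and its upper block consists of $\rho^{-s}$. The same rule applies to $\psi^{s'}$. For $P_A$ and $P_B$, the expected cell assigns the blocks of $Q$ to $G_n$.

\begin{Lemma}\label{cells}
Only the expected cell contributes to $W_n^s$, $W_{n,c}^s$, $W_k^{s'}$, $W_{k,c}^{s'}$, $A^{ss'}$, $B^{ss'}$, $C_A$ and $C_B$.
\end{Lemma}
\begin{proof}
Suppose that a cell contributes. Lemma~\ref{geo}(1) assigns eigenvalues to its pieces, at which every factor of the Levi subgroup has a non-zero ordinary part. Their colours multiply to the colour of $\nu_\beta$ on each block $\beta$ of $\wt Q$. By the central character, on each block of a factor $G_j$ they multiply to the $j$-th power of the colour of the expected letter.

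\emph{Step 1: a factor $G_n$ receives the expected letters.} Work at $v\in\Sigma$. Suppose that $G_n$ takes $c_\beta$ coordinates, in $p_\beta\leq2$ pieces, from each block $\beta$ of the letters $\rho^\pm$. Its remaining $\sum(n_\beta-c_\beta)$ coordinates are blocks of size one. So it has $\sum_\beta(p_\beta+n_\beta-c_\beta)$ pieces. Each term is at least $1$, and if all are equal to $1$ then every piece is a whole block.

If equality holds at every $v\in\Sigma$, all the pieces have known colours. As the $\zeta_i$ have distinct prime orders larger than $n$, the central character forces the expected letters. Otherwise the induced parabolic subgroup of $G_n$ has more blocks than $Q$, and Corollary~\ref{weakG} applies. It shows that a piece of size $j$ has colour $\zeta_1^j$ in one block of $G_n$, and $\zeta_2^j$ in the other. So no letter $\psi^\pm$ or $\sigma$ is used, and the two blocks together fill the letters $\rho^\pm$. Comparing colours on each $\beta$ shows that they do so in the expected way.

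This deals with $W_n^s$ and $W_{n,c}^s$. The same count at each $v|p$ deals with $C_A$ and $C_B$.

\emph{Step 2: $A$ and $B$.} By Step 1, the factors $G_k$ and $U_r$ share the letters $\psi^\pm$ and $\sigma$. The factor $U_r$ has no boundary cohomology, so its pieces have trivial colour by Corollary~\ref{weakU}. Thus $G_k$ receives all $2k$ letters $\psi^\pm$. The central character separates $\psi^+$ from $\psi^-$.

\emph{Step 3: $W_k$ and $W_{k,c}$.} Suppose first that the boundary of $U_{n+r}$ has a non-zero ordinary part at the assigned eigenvalues. This boundary reduces to the face for $G_n\times U_r$. Lemma~\ref{geo}(1) refines our assignment to one of the kind treated in Step 2, and we are done. Otherwise $\pi$ and $\pi_c$ have the same localised ordinary part, and Corollary~\ref{weakU} applies. The pieces of $U_{n+r}$ then have colours in $\langle\zeta_1,\zeta_2\rangle$. Again $G_k$ receives all the letters $\psi^\pm$, and the central character separates them.
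\end{proof}

We next compute the shift for the expected cell of a Levi subgroup $G_j\times U_{h-j}$. Let $\mathcal Y$ and $\mathcal X$ be the sets of coordinates in its lower and upper blocks. Let $\inv'$ count the pairs in which a coordinate of $\mathcal Y$ precedes one of $\mathcal X$. For a coordinate $y$, let $\mathrm{ht}'(y)$ be the number of coordinates before it that lie in neither set. Counting pairs gives
\begin{equation}\label{shift}
d_w=f\bigl(h^2-(h-j)^2+\Delta-\inv'\bigr),\qquad\Delta=\sum_{y\in\mathcal Y}\mathrm{ht}'(y)-\sum_{x\in\mathcal X}\mathrm{ht}'(x).
\end{equation}

\begin{Lemma}\label{walls}
In degrees $d-1$ and $d$, the map $u^j$ has the same kernel and cokernel as a direct sum of four maps, each from one $H^j(W_a^{ss'})$ to a direct summand of $H^j(A^{ss'}\oplus B^{ss'})$. One of them is $H^j(W_a^{++})\to H^j(A^{++})$ if the word is $\omega_A(i)$. It is $H^j(W_a^{++})\to H^j(B^{++})$ if the word is $\omega_B(i)$.
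\end{Lemma}
\begin{proof}
For $W_n^s$ we have $|\Delta-se_\rho|\le2nk$ and $0\leq\inv'\le n^2$. The factor $G_n$ has cohomology in degrees $[0,n^2f)$. By Lemma~\ref{cells}, \eqref{shift} and Theorem~\ref{van}(2) for $U_{k+r}$,
\[
W_n^s\text{ lies in degrees }\geq d+f(se_\rho-a^2),\qquad W_{n,c}^s\text{ lies in degrees }\leq d+f(se_\rho+a^2).
\]
The same bounds hold for $W_k^{s'}$ and $W_{k,c}^{s'}$, with $s'e_\psi$ in place of $se_\rho$.

For $\omega_A(i)$ we have $e_\rho\geq2a^2$ and $e_\psi\le-2a^2$. In degrees $d-1$ and $d$, the complexes $W_n^+$ and $W_k^-$ therefore have no cohomology. In the same degrees, $W_n^-\oplus W_k^+$ maps isomorphically to $A^{-+}\oplus A^{--}\oplus B^{++}\oplus B^{-+}$. Cancel these terms. What remains is the direct sum of
\[
W_a^{++}\to A^{++},\qquad W_a^{+-}\to A^{+-}\oplus B^{+-},\qquad W_a^{-+}\to0,\qquad W_a^{--}\to B^{--}.
\]
For $\omega_B(i)$ the signs of $e_\rho$ and $e_\psi$ are reversed. Then $A^{++}$ is cancelled by $W_n^+$, while $B^{++}$ remains.
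\end{proof}

\begin{Lemma}\label{torsion}
The module $H^d(\cD\pi_\partial)$ is torsion.
\end{Lemma}
\begin{proof}
Interior cohomology of $G_j$ in characteristic $0$ comes from the discrete spectrum. By \cite[II.6.12]{BW00}, it vanishes unless the weight is pure. Purity means that the weights at $\iota$ are a translate of the negatives of those at $\iota c$.

By Lemma~\ref{cells}, each summand of $A$ and $B$ is built from cohomology of $G_k$ whose weights are those of the letters $\psi^\pm$. These are not pure, by (W2) and $k\ge2$. That cohomology is interior, as $\psi^\pm$ is residually irreducible. So $A$ and $B$ are torsion.

It follows that $H^*(W_a)[1/p]$ lies in the image of the compactly supported cohomology of the open stratum. By (H2) and the theorems of van Est and Kostant, this image is induced from interior cohomology of $G_a\times U_r$. Each weight of $G_a$ that occurs corresponds, at $\iota$, to two disjoint sets of $a$ weights of $\wt\cT$. Purity would match these sets into $a$ disjoint pairs with a common difference. At most $n<a$ of the pairs lie within the letters $\rho^\pm$, which contradicts (W2). So $W_a$ is torsion. Now use \eqref{mv} and Lemma~\ref{walls}.
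\end{proof}

\subsection{Degree shifting}
Let $J_\omega\subset\bT$ be the ideal generated by the image under $\mathcal S_\omega$ of the annihilator of $H^d(\cD_{\wt\cT}\pi(U_h))$.

\begin{Prop}\label{ds}
\begin{enumerate}
\item $J_\omega^2$ kills $H^{fi}(Z_A)$ if $\omega=\omega_A(i)$, and kills $H^{fi}(Z_B)$ if $\omega=\omega_B(i)$.
\item $\fa_v\Lambda\subset\theta_a(J_\omega)\Lambda$.
\end{enumerate}
\end{Prop}
\begin{proof}
(1) We treat $\omega_A(i)$; the other case is identical. By Proposition~\ref{mid}, the annihilator kills $H^d(\cD\pi_\partial)$. By \eqref{mv} and Lemma~\ref{walls}, its square kills $H^d$ of the fibre of $W_a^{++}\to A^{++}$. The summand $g=1$ of this fibre is obtained by applying $\cD I_P$ to the exterior product of $\pi(U_r,K_\sigma)$ with the fibre of $\pi(G_a,K_a)\to\pi_{P_A}$.

For the expected cell, $\Delta=e_\rho+e_\psi$ and $\inv'=\inv$. So \eqref{table} and \eqref{shift} give $d-d_w=fi+r^2f$. The localised complex $\cD\pi(U_r)$ is a free module in degree $r^2f$. It contains a saturated line with the eigenvalues of $\sigma$. By Lemma~\ref{geo}(2), $H^{fi}(Z_A)$ is thus a subquotient of $H^d$ of the fibre, with $\wt\bT$ acting through $\mathcal S_\omega$.

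(2) Put $\Lambda'=\Lambda/\theta_a(J_\omega)\Lambda$, which we may assume non-zero. The map $\wt\bT\to\Lambda'$ factors through a local factor $\wt T$ of the image of $\wt\bT$ in $\mathrm{End}\,H^d(\cD\pi)$. By Lemma~\ref{torsion}, Proposition~\ref{mid} describes the points $x$ of $\wt T$. By Chebotarev, the characteristic polynomials of $(r_x)$ lie in $\wt T$ and map to those of $\varrho$.

The blocks of the letter $\rho^+$ are consecutive. They give an $n$-dimensional subquotient $\rho_x$ of $r_x|_{G_{F_v}}$. By central characters, $\det\rho_x(\varphi_v)$ has colour $\zeta_1^n$. Hence all the eigenvalues of $\rho_x(\varphi_v)$ have colour $\zeta_1$, and they reduce to those of $\ov\rho^+(\varphi_v)$. Lemma~\ref{lift} applies. After untwisting by $\chi_1\epsilon^{-t}$, it gives $\wt\rho$ over $\wt T$ whose image over $\Lambda'$ is conjugate to $\rho|_{G_{F_v}}$.

Choose a power series ring $\wt T'$ over $\wt T$ that surjects onto $\Lambda'$. Lift the conjugating matrix to $\wt T'$, so that $\wt\rho$ lifts $\rho|_{G_{F_v}}$ exactly. At each $\ov\bZ_p$-point of $\wt T'$, the representation $\wt\rho$ and the untwisted $\Pi_{x,\beta}$ form one of the pairs defining $\fa_v$. These points separate the elements of $\wt T'$. So $\fa_v$ vanishes in $\wt T'$, and hence in $\Lambda'$.
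\end{proof}

The next lemma reaches the degrees not divisible by $f$. Compare \cite[\S5.4]{ACC23}.

\begin{Lemma}\label{torus}
Let $Z=Z_A$ or $Z_B$. There are $\bT$-modules $M^j$, zero unless $0\le j\le f(a^2-1)$, such that
\[
H^j(Z)\cong\bigoplus_{q=0}^{f-1}(M^{j-q})^{\oplus\binom{f-1}{q}}.
\]
In particular, an ideal that kills $H^{fi}(Z)$ for $0\le i\le a^2$ kills $H^*(Z)$.
\end{Lemma}
\begin{proof}
By (H1), $Z/\varpi^m$ is a Hecke summand of the cohomology of a compactified space $\ov X$ of level $K_a\mathcal Q_a(0,c)$, relative to a face. Put $\mathcal A=\mathbf R_{>0}^f/\mathbf R_{>0}$. The torus $\mathcal Z=\mathcal A/\cE$, of dimension $f-1$, acts on $\ov X$ through the centre and preserves the faces. By (W1), $\cE$ acts trivially on the coefficients. So the action lifts to the local system.

The determinant maps $\ov X$ to a compact abelian Lie group, which does not depend on $c$. By \eqref{units}, its identity component is $\mathcal A/\cE^a$, and the $a$-th power map identifies this with $\mathcal Z$. Choose a homomorphic retraction onto the identity component. We obtain an equivariant map $\ov X\to\mathcal Z$, and so a decomposition $\ov X=\mathcal Z\times\ov X{}^1$ of the space, its faces and the local system. A Hecke correspondence is the product of a translation of $\mathcal Z$ with a correspondence on $\ov X{}^1$. Translations act trivially on $H^*(\mathcal Z)$. The K\"unneth formula, which is compatible with varying $m$ and $c$, gives the result.
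\end{proof}

\subsection{The end of the proof}
Let $J$ be the product of the ideals $J_\omega^2$ over all $2(a^2+1)$ words. By Proposition~\ref{ds}(1) and Lemma~\ref{torus}, $J$ kills $H^*(Z_A)$ and $H^*(Z_B)$. So it kills the kernels and cokernels of
\begin{equation}\label{two}
H^j(C_A)\longleftarrow H^j(C)\longrightarrow H^j(C_B)
\end{equation}
for all $j$.

Since $K_a$ is normal in the integral points, all the levels $K_g$ in \eqref{ind} for $P_A$ and $P_B$ equal $K_M=K_a\cap(G_n\times G_k)$. Let $D$ be the localisation of $\cD_{\cT\boxtimes\kappa}\pi(G_n\times G_k,K_M)$. By Lemmas~\ref{cells} and~\ref{geo}(2), $C_A$ and $C_B$ are non-empty direct sums of copies of $D[-d_A]$ and $D[-d_B]$, compatibly with $\bT$. The order of the blocks of $Q_a$ is $\rho\psi^k$ at $v\in\Sigma$ and $\psi^{k-1}\rho\psi$ at $v^c$. Hence
\[
d_A=fn(k-1)<d_B=fn(k+1).
\]

Suppose that an ideal $\mathfrak b$ kills $H^{j-d_B}(D)$. By \eqref{two}, $\mathfrak bJ$ kills $H^j(C)$, and then $\mathfrak bJ^2$ kills $H^{j-d_A}(D)$. The complex $D$ lies in degrees $[0,a^2f)$. By induction on the degree, $J^{2a^2f}$ kills $H^*(D)$. So $J^{4a^2f}$ kills $H^*(D/\varpi^m)$.

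Now untwist $D/\varpi^m$ by $\chi_1$ and $\xi\chi_2$. As $\kappa\equiv\cT_0\xi\pmod{\varpi^m}$, this changes the type to $\cT\boxtimes\cT_0$. Apply Hochschild--Serre to the normal subgroup $K_M\subset K\times K_0$. We find that $J^{4a^4f^2}$ kills the localised cohomology of
\[
\bigl(\cD_\cT\pi(G_n,K)/\varpi^m\bigr)\otimes_\cO^{\mathbf L}\cD_{\cT_0}\pi(G_k,K_0).
\]
The torsion-free quotient of the cohomology of the second factor contains a saturated line with the eigenvalues of $\psi_0$. By the K\"unneth formula over $\cO$, the localisation of $H^*(\cD_\cT\pi(G_n,K)/\varpi^m)$ is therefore a subquotient, up to a shift. On it $\bT$ acts through the first map of \eqref{theta}. The annihilator of this localisation generates the same ideal of $\Lambda$ as $\mathfrak J$ does. Thus
\[
\theta_a(J)^{4a^4f^2}\subset\theta(\mathfrak J)\Lambda.
\]
On the other hand, Proposition~\ref{ds}(2) gives $(\fa_v\Lambda)^{4(a^2+1)}\subset\theta_a(J)\Lambda$. Since $a\le n+5$, Theorem~\ref{tech} holds with
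\[
N_0=16\bigl((n+5)^2+1\bigr)(n+5)^4f^2.
\]
This completes the induction, and with it the proof of Theorem~\ref{main}. \qed

\end{document}
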